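\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cO{{\mathcal O}}
\def\fD{{\mathfrak D}}
\def\bu{{\mathbf u}}
\def\eps{\varepsilon}

\begin{document}

\title[Bilinear Character Sums and Paley Cliques]{Bilinear Character Sums and Paley Cliques down to the Cube Root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that bilinear sums of the Legendre symbol modulo $p$, over arbitrary sets of size at least $p^{1/3+\eps}$ and with arbitrary bounded weights, are smaller than the trivial bound by a factor depending only on $\eps$. We also show that the Paley graph of prime order $p$ has clique number at most $p^{1/3+o(1)}$, where the best previous exponent was $2/5$. Both results come from one theorem on a proper multiplicative subgroup of large order $t$: if two sets $\cA$ and $\cB$ have at least $t^\eps$ elements and $|\cA|^2|\cB|\ge t^{1+\eps}$, then a positive proportion of the sums $a+b$ fall outside the subgroup.
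\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is an odd prime and $\chi$ is a nontrivial multiplicative character of the field $\F_p$, with $\chi(0)=0$. For sets $\cA,\cB\subseteq\F_p$ of cardinalities $A$ and $B$, and complex weights with
\begin{equation}\label{eq:weights}
\max_{a\in\cA}|\alpha_a|\le 1,\qquad \max_{b\in\cB}|\beta_b|\le 1,
\end{equation}
we study the sums
\[
S_\chi(\cA,\cB;\alpha,\beta)=\sum_{a\in\cA}\sum_{b\in\cB}\alpha_a\beta_b\,\chi(a+b).
\]

Vinogradov's classical estimate
\begin{equation}\label{eq:Vin}
|S_\chi(\cA,\cB;\alpha,\beta)|\le\sqrt{pAB}
\end{equation}
is nontrivial for $AB>p$, while the Paley graph conjecture predicts cancellation as soon as $A,B\ge p^\eps$. Karatsuba~\cite{Kar} obtained a power saving for $A\ge p^{1/2+\eps}$ and $B\ge p^\eps$. Sets which are both smaller than $p^{1/2}$ have been treated under additional structural assumptions, see for example~\cite{Chang,FI}.

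The fourth moment of these sums over all characters is a basic object of sum-product theory. For $\cB=-\cA$ and unit weights it counts the solutions to
\[
(a_1-a_2)(a_3-a_4)=(a_5-a_6)(a_7-a_8)\ne0,\qquad a_1,\ldots,a_8\in\cA.
\]
Macourt, Petridis, Shkredov and Shparlinski~\cite{MPSS} bounded this number by $A^{84/13}p^{o(1)}$ for $A\le p^{1/2}$ and applied it to trilinear exponential sums. Much stronger incidence theorems have since become available~\cite{Lew,PSTX}. However, for an interval the number of solutions is at least of order $A^6$, so no general bound on it can say anything about a single character when $A\le p^{1/2}$.

For a single character and arbitrary sets, progress has come from Stepanov's method. It concerns the extreme situation in which
\begin{equation}\label{eq:contain}
\cA+\cB\subseteq\cG\cup\{0\}
\end{equation}
for a proper subgroup $\cG\subseteq\F_p^*$ of order $t$. Hanson and Petridis~\cite{HP} proved that~\eqref{eq:contain} implies
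\begin{equation}\label{eq:HP}
AB\le t+|\cA\cap(-\cB)|.
\end{equation}
Very recently Cochrane~\cite{Coch} passed the square root barrier, showing that~\eqref{eq:contain} implies
\begin{equation}\label{eq:Coch}
\min\{A,B\}<10\,t^{2/5}.
\end{equation}
Thus the Paley graph of order $p$ has clique number $\omega_p=O(p^{2/5})$, and the unweighted sums satisfy the strict inequality $|S_\chi|<AB$ for $A,B\ge10p^{2/5}$.

In this paper we lower the exponent to $1/3$, and we replace the existence of one sum outside the subgroup by a positive proportion of such sums. Our main result, Theorem~\ref{thm:main} below, gives such a proportion whenever
\[
A,B\ge t^{\eps}\qquad\text{and}\qquad A^2B\ge t^{1+\eps}.
\]
For subgroups of bounded index this region joins Karatsuba's range to the balanced range $A,B\ge p^{1/3+\eps}$. In particular, for the Legendre symbol, or any character of fixed order, and for large $p$ we have
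\begin{equation}\label{eq:new1}
|S_\chi(\cA,\cB;\alpha,\beta)|\le(1-\eta)AB\qquad\text{if } A,B\ge p^{1/3+\eps},
\end{equation}
where $\eta>0$ depends only on $\eps$ and the order of $\chi$, see Theorem~\ref{thm:char}. We are not aware of any previous bound of this form for arbitrary sets of size $p^{1/2-\delta}$ with a fixed $\delta>0$. We also obtain
\[
\omega_p\le p^{1/3+o(1)},
\]
see Corollary~\ref{cor:Paley}. We stress that the saving in~\eqref{eq:new1} is a constant factor. We do not prove the bound $o(AB)$ which the Paley graph conjecture predicts.

Our starting point is an idea of Cochrane~\cite{Coch}. He considers products of two binomial series, indexed by $(u,v)\in\cB^2$, and multiplies their coefficients by polynomials of low degree in $u$ and $v$. A differential equation then makes the span of these functions unexpectedly small. We use this mechanism, in Lemma~\ref{lem:rec}, for products of many series. The main new ingredient is Theorem~\ref{thm:lower}, a lower bound for such spans on an arbitrary grid of any dimension, which loses only an absolute constant for each coordinate. We compare it with an upper bound, Lemma~\ref{lem:upper}, which uses the differential equation twice and tolerates a positive proportion of exceptions to~\eqref{eq:contain}.

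\section{Notation}

We write $X\ll Y$ or $X=O(Y)$ if $|X|\le cY$ for an absolute constant $c$. Logarithms are natural.

We denote by $\K$ an algebraic closure of $\F_p$. Spans and dimensions are over $\K$ unless another field is named. For subspaces $X$ and $Y$ of a $\K$-algebra, $XY$ is the span of all products of an element of $X$ and an element of $Y$, so that $\dim XY\le\dim X\dim Y$.

All derivatives are taken with respect to the variable $x$. A polynomial $G\in\K[x,u]$ has \emph{bidegree at most} $(D,e)$ if $\deg_xG\le D$ and $\deg_uG\le e$.

\section{Some spaces of functions on a grid}\label{sec:spaces}

Let $k,q,e,T$ be positive integers, and let $\cB_1,\ldots,\cB_k\subseteq\F_p$ be pairwise disjoint sets, each of cardinality
\[
n=qe.
\]
For $I\subseteq\{1,\ldots,k\}$ we introduce the following objects.

\begin{itemize}
\item $\Omega_I=\prod_{i\in I}\cB_i$ is the grid, and $R_I$ is the algebra of $\K$-valued functions on it, with coordinate functions $u_i$, $i\in I$. In particular $R_\emptyset=\K$.

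\item $P_I(s)\subseteq R_I$ is the span of the monomials of degree at most $s$ in each $u_i$.

\item $g_I$ and $h_I$ are the elements of $R_I[x]$ given by
\[
g_I=\prod_{i\in I}(x+u_i),\qquad h_I=g_I^T.
\]
We regard them as vectors in $\K(x)^{\Omega_I}$, with all operations performed coordinatewise.

\item $W_I(\ell)$ is the $\K(x)$-span of the vectors $w\,h_I^{(j)}$ with $w\in P_I(3e)$ and $0\le j<\ell$. Its dimension over $\K(x)$ is $\rho_I(\ell)$.

\item For $a\in\K$, $W_I(\ell,a)\subseteq R_I$ is the span of the values of the same vectors at $x=a$. Its dimension is $\rho_I(\ell,a)$.
\end{itemize}

We omit the subscript when $I=\{1,\ldots,k\}$. Finally, $V\subseteq R$ is the span of all coefficients of the polynomials $w\,h\in R[x]$ with $w\in P(3e)$. Every $w\,h^{(j)}$ lies in $V[x]$, and so for every $\ell$
\begin{equation}\label{eq:rhoV}
\rho(\ell)\le\dim V.
\end{equation}

It may help to indicate the orders of magnitude, ignoring factors of the form $C^kq^{O(1)}$. We choose $T$ close to $t$, and $k$ so that $q^k$ is about $t/e$. In Section~\ref{sec:lower} we show that $e^{-k}\dim V$ is at least about $t/e$. In Section~\ref{sec:upper} we show that under~\eqref{eq:contain} it is at most about $(t/Ae)^2$. Hence $A^2e$ is at most about $t$, and $e$ can be taken almost as large as $B$.

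\section{A lower bound on $\dim V$}\label{sec:lower}

No subgroup appears in this section. We first show that the dimension $\rho_I$ does not drop much at a typical point $-b$, provided that twice as many derivatives are allowed. This is a Wronskian argument of the kind used by Guruswami and Kopparty~\cite{GK}.

\begin{lemma}\label{lem:special}
Let $1\le\ell\le T$ with $2\ell\le p$, and let $i\notin I$. Then
\[
\sum_{b\in\cB_i}\rho_I(2\ell,-b)\ge(n-k)\rho_I(\ell).
\]
\end{lemma}

\begin{proof}
Put $r=\rho_I(\ell)$. Choose $r$ of the vectors $w\,h_I^{(j)}$ spanning $W_I(\ell)$ as rows, and a set $\Omega'\subseteq\Omega_I$ of $r$ coordinates as columns, so that the resulting determinant $\Phi\in\K[x]$ is nonzero. Each entry in the column $\bu$ is the product of $g_I(x,\bu)^{T-\ell}$ and a polynomial of degree at most $k\ell$. Since the sets $\cB_1,\ldots,\cB_k$ are disjoint, $g_I(-b,\bu)\ne0$ for $b\in\cB_i$. Therefore
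\begin{equation}\label{eq:zeros}
\sum_{b\in\cB_i}\operatorname{ord}_{x=-b}\Phi\le k\ell r.
\end{equation}

Fix $b\in\cB_i$. The vectors $c\in\K^{\Omega'}$ orthogonal to the restriction of $W_I(2\ell,-b)$ to $\Omega'$ form a space of dimension at least $r-\rho_I(2\ell,-b)$. For such a vector and any $w\in P_I(3e)$, all derivatives of order less than $2\ell$ of the polynomial
\[
\sum_{\bu\in\Omega'}c_\bu w(\bu)h_I(x,\bu)
\]
vanish at $-b$. As $2\ell\le p$, this polynomial is divisible by $(x+b)^{2\ell}$, and its derivatives of order less than $\ell$ are divisible by $(x+b)^\ell$. Thus, after invertible column operations over $\K$, at least $r-\rho_I(2\ell,-b)$ columns are divisible by $(x+b)^\ell$. This gives
\[
\operatorname{ord}_{x=-b}\Phi\ge\ell\bigl(r-\rho_I(2\ell,-b)\bigr),
\]
and the result follows from~\eqref{eq:zeros}.
\end{proof}

Next we need an interpolation result in which the number of coefficients exceeds the number of conditions only by a constant factor. The proof is of Cayley--Bacharach type. The use of a polynomial together with its derivative along parallel lines is as in Lewko~\cite{Lew}.

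\begin{lemma}\label{lem:interp}
Let $\cB\subseteq\F_p$ have $n=qe$ elements, and let $N\ge e$ be an integer with $qN<p$. For any polynomials $f_b\in\K[x]$, $b\in\cB$, there is $G\in\K[x,u]$ of bidegree at most $(3qN,3e)$ such that
\[
G(x,b)\equiv f_b(x)\pmod{(x+b)^N},\qquad b\in\cB.
\]
\end{lemma}

\begin{proof}
Put $D=qN$, so that $\max\{n,N\}\le D<p$. The homomorphism
\[
\K[x,u]\longrightarrow\prod_{b\in\cB}\K[x]/(x+b)^N,\qquad G\longmapsto(G(x,b))_{b\in\cB},
\]
is surjective. Let $\mathfrak a$ be its kernel. If the lemma fails, there is a nonzero linear functional $\lambda$ on $\K[x,u]$ which vanishes on $\mathfrak a$ and on all polynomials of bidegree at most $(3D,3e)$. For a polynomial $F$ we write $F\lambda$ for the functional $Q\mapsto\lambda(FQ)$.

Since $(D+1)(e+1)>nN$, there is a nonzero $F\in\mathfrak a$ of bidegree at most $(D,e)$, and $F\lambda=0$. Multiply $\lambda$ by the irreducible factors of $F$ one at a time. In this way we find a divisor $F_1$ of $F$ and an irreducible factor $H$ of $F$ with
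\[
\mu=F_1\lambda\ne0,\qquad H\mu=0.
\]
The functional $\mu$ vanishes on $\mathfrak a$ and on all polynomials of bidegree at most $(2D,2e)$. Write
\[
\mu(Q)=\sum_{b\in\cB}\mu_b(Q(x,b)),
\]
where $\mu_b$ is a functional on $\K[x]/(x+b)^N$. Let $m_b\ge0$ be the least integer such that $\mu_b$ vanishes on all multiples of $(x+b)^{m_b}$. Since $H\mu=0$, each $\mu_b$ vanishes on all multiples of $H(x,b)$, and hence
\begin{equation}\label{eq:contact}
(x+b)^{m_b}\mid H(x,b),\qquad b\in\cB.
\end{equation}

Suppose that $H$ does not depend on $x$. Then it is linear in $u$, and by~\eqref{eq:contact} at most one $\mu_b$ is nonzero. As $\mu$ vanishes on $1,x,\ldots,x^{N-1}$, we get $\mu=0$, a contradiction.

So $1\le\deg_xH<p$, and the derivative $H'$ is nonzero and coprime to $H$. By~\eqref{eq:contact}, $(x+b)^{m_b}$ divides $(x+b)H'(x,b)$. Therefore
\[
\mu(H'Q)=\sum_{b\in\cB}c_b\,Q(-b,b)
\]
with some constants $c_b$. The left side vanishes for $Q=1,x,\ldots,x^{n-1}$, so all $c_b$ are zero. Hence $\mu$ vanishes on the ideal $(H,H')$.

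To reach a contradiction, it remains to see that the polynomials of bidegree at most $(2D,2e)$ span $\K[x,u]/(H,H')$. Let $(d_1,e_1)$ and $(d_2,e_2)$ be the exact bidegrees of $H$ and $H'$. Their bihomogenisations are coprime, and define a finite, possibly empty, subscheme $Z$ of $\mathbb P^1\times\mathbb P^1$. Its ideal sheaf has the Koszul resolution
\begin{align*}
0&\to\cO(2D-d_1-d_2,\,2e-e_1-e_2)\\
&\to\cO(2D-d_1,\,2e-e_1)\oplus\cO(2D-d_2,\,2e-e_2)\to\cI_Z(2D,2e)\to0.
\end{align*}
The three line bundles have nonnegative bidegrees and so have no higher cohomology. Thus $H^1(\cI_Z(2D,2e))=0$. It follows that the sections of $\cO(2D,2e)$ surject onto those of its restriction to $Z$, and in particular onto the coordinate ring $\K[x,u]/(H,H')$ of the affine part of $Z$.
\end{proof}

We now come to the inductive step. We construct many elements of $h_I^{-1}W_I(L)$ of small degree, and distinguish them by their poles.

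\begin{lemma}\label{lem:step}
Suppose that $n\ge2k$. Let $\ell\ge e$ be an integer such that
\[
L=32q\ell\le\min\{T,p-T\}.
\]
Then for every nonempty $I$ we have
\[
\rho_I(L)\ge\frac n8\,\min_{i\in I}\rho_{I\setminus\{i\}}(\ell).
\]
\end{lemma}

\begin{proof}
Fix $i\in I$ and $b\in\cB_i$, and write $I'=I\setminus\{i\}$ and $z=x+b$. Fix also a monomial $w=\prod_{j\in I'}u_j^{\gamma_j}$ with all $\gamma_j\le3e$, and integers
\[
0\le s<2\ell,\qquad 1\le m\le L/2.
\]

With $\partial=d/dx$, consider the differential operator
\[
\fD=\partial^{m+s}\prod_{r=0}^{s-1}(z\partial-T-r).
\]
Its order is $m+2s<m+4\ell\le L$. It does not increase the degree of a polynomial, and $\fD h_I$ is divisible by $g_I^{T-m-2s}$. Checking on powers of $z$, we see that for every polynomial $f$
\[
\prod_{r=0}^{s-1}(z\partial-T-r)\,(z^Tf)=z^{T+s}f^{(s)}.
\]
At the points of the grid with $u_i=b$ we have $h_I=z^Th_{I'}$, and $h_{I'}(-b)$ is nowhere zero. So at these points
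\begin{equation}\label{eq:polar}
\frac{\fD h_I}{h_I}=\kappa\,\frac{h_{I'}^{(s)}(-b)}{h_{I'}(-b)}\,z^{-m}+\text{higher powers of }z,
\end{equation}
where
\[
\kappa=(T+s)(T+s-1)\cdots(T-m+1).
\]
All factors of $\kappa$ lie between $1$ and $p-1$, so $\kappa\ne0$ in $\K$. At the points with $u_i\ne b$ the quotient $\fD h_I/h_I$ is regular at $x=-b$.

We next lower the order of all other poles. We apply Lemma~\ref{lem:interp} with $N=4\ell$, noting that $4q\ell<L<p$. It gives $G_i\in\K[x,u]$ with
\[
G_i(-b,b)=1,\qquad (x+c)^{4\ell}\mid G_i(x,c)\quad\text{for }c\in\cB_i\setminus\{b\}.
\]
For $j\in I'$ and $c\in\cB_j$, the polynomial $x+b$ is invertible modulo $(x+c)^{4\ell}$. So the same lemma gives $\widetilde G_j$ for which $G_j=u^{\gamma_j}+(x+b)\widetilde G_j$ satisfies
\[
(x+c)^{4\ell}\mid G_j(x,c)\quad\text{for }c\in\cB_j.
\]
All the $G_j$, $j\in I$, have bidegree at most $(12q\ell+1,3e)$. Define
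\[
y=y_{i,b,w,s,m}=\frac{\fD h_I}{h_I}\prod_{j\in I}G_j(x,u_j)\in h_I^{-1}W_I(L).
\]
This vector has the following properties.

\begin{itemize}
\item[(i)] At $x=-b$ it has a pole of order at most $m$. By~\eqref{eq:polar}, the coefficient of $(x+b)^{-m}$ equals $\kappa\,w\,h_{I'}^{(s)}(-b)/h_{I'}(-b)$ where $u_i=b$, and is zero elsewhere.

\item[(ii)] All its other finite poles have order less than $m$. Indeed, the coordinate $\bu$ of $\fD h_I/h_I$ has poles only at the points $-u_j$, of order less than $m+4\ell$. If $u_j\ne b$, then $G_j(x,u_j)$ vanishes there to order at least $4\ell$.

\item[(iii)] The coordinates of $g_I^Ly$ are polynomials of degree at most $|I|(L+12q\ell+1)<2|I|L$.
\end{itemize}

For each pair $(i,b)$, choose $\rho_{I'}(2\ell,-b)$ pairs $(w,s)$ for which the functions $w\,h_{I'}^{(s)}(-b)$ are linearly independent. We claim that the corresponding vectors $y_{i,b,w,s,m}$, over all $i$, $b$ and $m$, are linearly independent over $\K$. Given a nontrivial relation, take the largest $m$ which occurs in it, and a pair $(i,b)$ which occurs with this $m$. Note that $b$ determines $i$. By (i) and (ii), only terms with these $i$, $b$ and $m$ contribute to the coefficient of $(x+b)^{-m}$ in the expansion at $-b$. By (i) their contributions are linearly independent, which proves the claim.

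On the other hand, all the vectors $g_I^Ly$ lie in a $\K(x)$-space of dimension $\rho_I(L)$. This space projects injectively to some $\rho_I(L)$ coordinates. By (iii), the $\K$-span of these vectors therefore has dimension at most $2|I|L\rho_I(L)$. Using Lemma~\ref{lem:special}, we obtain
\[
2|I|L\rho_I(L)\ge\frac L2\sum_{i\in I}\sum_{b\in\cB_i}\rho_{I\setminus\{i\}}(2\ell,-b)\ge\frac{Ln}4\sum_{i\in I}\rho_{I\setminus\{i\}}(\ell),
\]
which gives the result.
\end{proof}

\begin{theorem}\label{thm:lower}
If $n\ge2k$ and $(32q)^ke\le\min\{T,p-T\}$, then
\[
\dim V\ge(n/8)^k.
\]
\end{theorem}

\begin{proof}
We have $\rho_\emptyset(e)=1$. By Lemma~\ref{lem:step} and induction on $|I|$,
\[
\rho_I\bigl((32q)^{|I|}e\bigr)\ge(n/8)^{|I|}
\]
for every $I$. We take $I=\{1,\ldots,k\}$ and apply~\eqref{eq:rhoV}.
\end{proof}

\section{A new bound for sums in subgroups}\label{sec:upper}

We keep the notation of Section~\ref{sec:spaces}. The next lemma is a version, for $k$ factors, of the reduction in~\cite[Section~3.2]{Coch}.

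\begin{lemma}\label{lem:rec}
For every integer $N\ge0$ there is a set $\cJ\subseteq\{0,\ldots,N\}$ with $|\cJ|\le k(N/e+1)$ such that, for every integer $\nu$,
\[
g^e\,(g^\nu)^{(j)}\in\sum_{i\in\cJ}P(e)[x]\,(g^\nu)^{(i)},\qquad 0\le j\le N.
\]
\end{lemma}

\begin{proof}
Put $f=g^\nu$. Differentiating the identity $gf'=\nu g'f$ exactly $j$ times gives
\[
g f^{(j+1)}=\sum_{r=1}^{\min\{k,j+1\}}\left(\nu\binom j{r-1}-\binom jr\right)g^{(r)}f^{(j+1-r)}.
\]
The polynomial $g$ and all its derivatives lie in $P(1)[x]$. Fix $j_0\ge0$. By induction on $s$ we deduce that
\[
g^sf^{(j)}\in\sum_{\substack{i\ge0\\ j_0-k<i\le j_0}}P(s)[x]\,f^{(i)}
\]
for all $j\ge0$ with $j_0-k<j\le j_0+s$. We take $s=e$, and let $j_0$ run through the multiples of $e$ in $[0,N]$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $T=t+J$ with positive integers $t$ and $J$, and let $\cA_0\subseteq\F_p$ be a set of cardinality $A_0$, where
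\[
kJ<p\qquad\text{and}\qquad A_0J>kT.
\]
Let $\varphi,\psi:\F_p\to\F_p$ be arbitrary functions. Suppose that for each $a\in\cA_0$ and each $i$ there are at most $e/q$ elements $b\in\cB_i$ with
\begin{equation}\label{eq:error}
a+b\ne0\qquad\text{and}\qquad(a+b)^t\ne\varphi(a)\psi(b).
\end{equation}
Then for every integer $m\ge0$ we have
\[
\dim V\le(12e)^k\left(q^mk^2\left(\frac{kJ}e+1\right)^2+q^{-m-1}kA_0\left(\frac Je+1\right)\right).
\]
\end{lemma}

\begin{proof}
For $0\le j<J$ put
\[
Q_j=g^{-t}h^{(j)}.
\]
This is an element of $R[x]$ which is divisible by $g$ and has degree at most $kJ-j$. Let $Z_a$ be the span of $Q_0(a),\ldots,Q_{J-1}(a)$. Since $\deg h=kT<A_0J$ and $J<p$, Hermite interpolation expresses each coefficient of $h$ as a $\K$-linear combination of the values $h^{(j)}(a)$ with $a\in\cA_0$ and $j<J$. Hence
\begin{equation}\label{eq:Hermite}
V\subseteq\sum_{a\in\cA_0}g(a)^tP(3e)Z_a.
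\end{equation}

We cover the spaces $Z_a$ in two ways. First, we apply Lemma~\ref{lem:rec} with $\nu=T$ and $N=J-1$, multiply by $g^{-t}$ and set $x=a$. All the $Q_j(a)$ vanish wherever $g(a)$ does, and on the rest of the grid we may divide by $g(a)^e$. This gives a subspace $Y_a\subseteq R$ with
\begin{equation}\label{eq:Ya}
Z_a\subseteq P(e)Y_a,\qquad \dim Y_a\le k(J/e+1).
\end{equation}

Second, fix $x_0\in\K\setminus\F_p$, so that $g(x_0)$ is invertible in $R$. As $kJ<p$, Taylor's formula expresses $Q_j(a)$ as a $\K$-linear combination of the $Q_j^{(s)}(x_0)$ with $s\le kJ-j$. By the Leibniz rule, $Q_j(a)$ lies in the span of the products
\[
(g^T)^{(i_1)}(x_0)\,(g^{-t})^{(i_2)}(x_0),\qquad 0\le i_1,i_2\le kJ.
\]
We apply Lemma~\ref{lem:rec} to both factors. This gives a subspace $Y\subseteq R$, \emph{independent of $a$}, with
\begin{equation}\label{eq:Y}
Z_a\subseteq P(2e)Y,\qquad\dim Y\le k^2(kJ/e+1)^2.
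\end{equation}

It remains to deal with the factor $g(a)^t$ in~\eqref{eq:Hermite}. For $b\in\cB_i$ let $\delta_{a,i}(b)=(a+b)^t-\varphi(a)\psi(b)$ if~\eqref{eq:error} holds, and $\delta_{a,i}(b)=0$ otherwise. Put
\[
\delta_{a,I}=\prod_{i\in I}\delta_{a,i}(u_i),\qquad\Psi_I=\prod_{i\notin I}\psi(u_i).
\]
Wherever $g(a)\ne0$ we have
\[
g(a)^t=\prod_{i=1}^k\bigl(\varphi(a)\psi(u_i)+\delta_{a,i}(u_i)\bigr)=\sum_I\varphi(a)^{k-|I|}\Psi_I\,\delta_{a,I}.
\]
The elements of $Z_a$ vanish at all other points of the grid. Therefore
\[
V\subseteq\sum_{|I|\le m}\Psi_IY\sum_{a\in\cA_0}\delta_{a,I}P(5e)\ +\ \sum_{|I|>m}\ \sum_{a\in\cA_0}\Psi_IY_a\,\delta_{a,I}P(4e).
\]

Every function in $\sum_a\delta_{a,I}P(5e)$ is a polynomial of degree at most $5e$ in each $u_i$ with $i\notin I$, whose coefficients are functions of the remaining variables. So for $|I|\le m$ this space has dimension at most
\[
n^{|I|}(5e+1)^{k-|I|}\le q^m(6e)^k.
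\]
Each $\delta_{a,i}$ is supported on at most $e/q$ points. So for $|I|>m$ and a fixed $a$, the space $\delta_{a,I}P(4e)$ has dimension at most
\[
(e/q)^{|I|}(4e+1)^{k-|I|}\le q^{-m-1}(6e)^k.
\]
There are $2^k$ sets $I$, and the result follows from~\eqref{eq:Ya} and~\eqref{eq:Y}.
\end{proof}

We can now prove our main result. No attempt has been made to optimise the constants.

\begin{theorem}\label{thm:main}
Let $\cG$ be a proper subgroup of $\F_p^*$ of order $t>1$. Let $\eps$ and the sets $\cA,\cB\subseteq\F_p$, of cardinalities $A$ and $B$, satisfy
\begin{equation}\label{eq:range}
\frac{40}{\sqrt{\log t}}\le\eps\le\frac12,\qquad A,B\ge t^\eps,\qquad A^2B\ge t^{1+\eps}.
\end{equation}
Then for any functions $\varphi,\psi:\F_p\to\F_p^*$ we have
\[
\bigl|\{(a,b)\in\cA\times\cB:\ a+b\notin\varphi(a)\psi(b)\cG\cup\{0\}\}\bigr|\ge2^{-450/\eps}AB.
\]
\end{theorem}

\begin{proof}
We first choose the parameters. Put
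\[
q=2^{\lceil220/\eps\rceil},\qquad\Delta=t^{\eps/10}.
\]
Since $\log q\le154/\eps$ and $\log\Delta\ge160/\eps$, we have
\[
2^{440}\le q\le\Delta\le t^{1/20}.
\]
Let
\[
A_0=\left\lceil\min\{A/4,\,t^{1/2}\}\right\rceil,\qquad e=\left\lfloor\min\{B\Delta^{-2},\,t/A_0\}\right\rfloor.
\]
By~\eqref{eq:range} we have $A_0^2B\ge\min\{A^2B/16,\,tB\}\ge t\Delta^{10}/16$, and
\begin{equation}\label{eq:sizes}
A_0\ge\Delta^{10}/4,\qquad e\ge\Delta^8/2,\qquad A_0e\le t,\qquad A_0^2e\ge t\Delta^8/32.
\end{equation}
Let $k$ be the largest integer with
\begin{equation}\label{eq:k}
(32q)^ke\le t/2.
\end{equation}
Then $k\ge1$, because $t/e\ge A_0\ge64q$. Since $q^k\le t$, we also have
\begin{equation}\label{eq:2k}
k\le2^{22k}\le q^{k\eps/10}\le\Delta.
\end{equation}
In particular, with $n=qe$,
\[
kn\le B,\qquad n\ge2k,\qquad e\ge4kq,\qquad A_0\ge6k^2.
\]

Call the pairs counted in the theorem \emph{exceptional}. Suppose that there are fewer than $2^{-450/\eps}AB\le AB/(4q^2)$ of them. Then at least $A/2$ elements $a\in\cA$ belong to at most $B/(2q^2)$ exceptional pairs.

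Choose disjoint sets $\cB_1,\ldots,\cB_k\subseteq\cB$ of cardinality $n$ uniformly at random. For $a$ as above, the number of exceptional pairs in $\{a\}\times\cB_i$ is hypergeometric. Its mean, and hence its variance, is at most $e/(2q)$. By Chebyshev's inequality it exceeds $e/q$ with probability at most $2q/e\le1/(2k)$. So for some choice of the $\cB_i$, at least $A/4$ elements $a$ have at most $e/q$ exceptional pairs in each of the $k$ sets $\{a\}\times\cB_i$. We fix this choice, and let $\cA_0$ consist of $A_0$ such elements.

Now put
\[
J=\lceil2kt/A_0\rceil\le3kt/A_0,\qquad T=t+J.
\]
Then $kJ\le t/2$, so $T\le3t/2$ and $A_0J\ge2kt>kT$. As $\cG$ is a proper subgroup, $p>2t$, and so $p-T\ge t/2$. Hence, by~\eqref{eq:k}, Theorem~\ref{thm:lower} applies. Lemma~\ref{lem:upper} also applies, with the functions $\varphi^t$ and $\psi^t$. Since $A_0e\le t$, we have
\[
\frac{kJ}e+1\le\frac{4k^2t}{A_0e},\qquad\frac Je+1\le\frac{4kt}{A_0e}.
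\]
Comparing the two bounds on $\dim V$, we obtain for every $m\ge0$
\[
\left(\frac{qe}8\right)^k\le16k^6(12e)^k\,\frac te\left(\frac{q^mt}{A_0^2e}+q^{-m-1}\right).
\]

The maximality of $k$ gives $t/e<64q(32q)^k$. We also have
\[
2^{10}k^6\,3072^k\le2^{22k}\le\Delta
\]
by~\eqref{eq:2k}. Together with~\eqref{eq:sizes}, this yields
\[
1\le2^{10}k^6\,3072^kq\left(\frac{q^mt}{A_0^2e}+q^{-m-1}\right)\le\Delta^2\left(32q^m\Delta^{-8}+q^{-m-1}\right).
\]
Finally we choose $m$ with $q^m\le\Delta^3<q^{m+1}$. The right side is then at most $32\Delta^{-3}+\Delta^{-1}<1$, which is a contradiction.
\end{proof}

\section{Applications}

We begin with the sums from the Introduction.

\begin{theorem}\label{thm:char}
Let $\chi$ have order $d\ge2$, and suppose that $\eps$, $\cA$ and $\cB$ satisfy~\eqref{eq:range} with $t=(p-1)/d$. Then for any weights as in~\eqref{eq:weights} we have
\[
|S_\chi(\cA,\cB;\alpha,\beta)|\le\left(1-2^{-450/\eps}d^{-2}\right)AB.
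\]
\end{theorem}

\begin{proof}
Write $S$ for the sum, and put $\eta=2^{-450/\eps}$. Two applications of the Cauchy inequality give
\[
|S|^4\le A^2B^2\sum_{\substack{a_0\in\cA\\ b_0\in\cB}}\ \sum_{\substack{a\in\cA\\ b\in\cB}}\chi(a+b)\overline\chi(a+b_0)\overline\chi(a_0+b)\chi(a_0+b_0).
\]
For each $(a_0,b_0)$, at least $\eta AB$ terms of the inner sum differ from $1$. This is clear if $a_0+b_0=0$. Otherwise it follows from Theorem~\ref{thm:main} with $\cG=\ker\chi$ and
\[
\varphi(a)=\frac{a+b_0}{a_0+b_0},\qquad\psi(b)=a_0+b,
\]
where zero values of $\varphi$ and $\psi$ are replaced by $1$. A term different from $1$ has real part at most $\max\{0,\cos(2\pi/d)\}\le1-4/d^2$. Hence
\[
|S|^4\le\left(1-4\eta d^{-2}\right)A^4B^4\le\left(1-\eta d^{-2}\right)^4A^4B^4.\qedhere
\]
\end{proof}

This contains~\eqref{eq:new1}. For comparison, a constant saving follows from~\eqref{eq:Vin} only when $AB>p$, and from~\cite{Kar} only when one of the sets has more than $p^{1/2}$ elements.

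\begin{theorem}\label{thm:sumset}
Let $\cG$ be a proper subgroup of $\F_p^*$ of order $t$, and let $\cA$ and $\cB$ be nonempty sets with $\cA+\cB\subseteq\cG\cup\{0\}$. Then
\[
\min\{A,B\}\ll t^{1/3}\exp\bigl(14\sqrt{\log t}\bigr).
\]
Moreover, if $B\ge\exp(40\sqrt{\log t})$, then
\[
A\ll(t/B)^{1/2}\exp\bigl(40\sqrt{\log t}\bigr).
\]
\end{theorem}

\begin{proof}
Since $A,B\le t+1$, we may assume that $t$ is large. Take $\eps=40/\sqrt{\log t}$ and $\varphi=\psi=1$ in Theorem~\ref{thm:main}. We find that either $\min\{A,B\}<t^\eps$ or $A^2B<t^{1+\eps}$. Both bounds follow, the second because $B\le2t$.
\end{proof}

The first bound replaces the exponent $2/5$ in~\eqref{eq:Coch} by $1/3+o(1)$. The second says that $B$ distinct additive shifts of $\cG$ have at most $(t/B)^{1/2}t^{o(1)}$ common elements, once $B\ge\exp(40\sqrt{\log t})$. This is essentially the square root of the bound given by~\eqref{eq:HP}.

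Recall that for $p\equiv1\pmod4$ the Paley graph has vertex set $\F_p$, two vertices being adjacent when their difference is a nonzero square.

\begin{cor}\label{cor:Paley}
The clique number of the Paley graph satisfies
\[
\omega_p\ll p^{1/3}\exp\bigl(14\sqrt{\log p}\bigr).
\]
Furthermore, let $0<\eps\le1/2$ be fixed and let $p$ be sufficiently large. Then every induced subgraph on at least $p^{(1+\eps)/3}$ vertices has edge density between $2^{-450/\eps}$ and $1-2^{-450/\eps}$.
\end{cor}

\begin{proof}
Let $\cG$ be the group of nonzero squares, let $\cA$ be the set of vertices in question, and put $\cB=-\cA$. The first claim follows from Theorem~\ref{thm:sumset}. For the second we apply Theorem~\ref{thm:main} with $\psi=1$ twice, first with $\varphi=1$ and then with $\varphi$ equal to a fixed nonsquare.
\end{proof}

For subgroups of order $t<p^{3/4}$ and the special case $\cB=-\cA$ of~\eqref{eq:contain}, the exponent $1/3$ can also be reached by inserting the incidence bound of~\cite{Lew} into an argument of Shkredov~\cite{Shkr}. That argument needs $\cG\cap(1-\cG)$ to be small, so it does not apply to the squares or to other subgroups of bounded index.

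The functions $\varphi$ and $\psi$ also allow us to treat shifted products, and hence Diophantine tuples.

\begin{cor}
Let $\cG$ be a proper subgroup of $\F_p^*$ of order $t$, and let $\lambda\in\F_p^*$. If $\cA\subseteq\F_p^*$ satisfies $a_1a_2+\lambda\in\cG\cup\{0\}$ for all distinct $a_1,a_2\in\cA$, then
\[
A\ll t^{1/3}\exp\bigl(14\sqrt{\log t}\bigr).
\]
\end{cor}

\begin{proof}
Since $A\le t+2$, we may assume that $t$ is large. Let $\cB=\{\lambda/a:\ a\in\cA\}$, $\varphi=1$, and $\psi(b)=b/\lambda$ for $b\in\cB$. For $b=\lambda/a_2$ we have $a_1+b=\psi(b)(a_1a_2+\lambda)$, so there are at most $A$ exceptional pairs. Take $\eps=40/\sqrt{\log t}$. If $A^3\ge t^{1+\eps}$, then Theorem~\ref{thm:main} gives $A\le2^{450/\eps}=t^{o(1)}$, which is impossible. Hence $A^3<t^{1+\eps}$.
\end{proof}

\end{document}
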